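\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\conn}{\leftrightarrow}

\title{Large Loops in the Mirror Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The mirror model with loop weight $n$ is a model of random loops on the square
lattice that are allowed to cross. Its loops are predicted to be large when
$n\le 2$ and exponentially small when $n>2$. We prove the first prediction under
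periodic boundary conditions: for every real $n\in(0,2]$ and all mirror weights,
loop diameters obey a polynomial lower bound. With crossings present, such a bound
was known only at $n=1$ and for some weights at $n=2$. The proof rests on two
correlation inequalities that hold on every 4-regular graph. Both come from an
extension of the Cai--Liu--Lu confinement theorem for the six-vertex model to real
loop weights.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the mirror model, each vertex of the square lattice holds a two-sided mirror
along one of the two diagonals, or is empty. A ray of light travels along the
edges, turns at mirrors, and goes straight through empty vertices. Equivalently, a
configuration $t$ selects at each vertex one of the three \emph{pairings} of its
four edges. On a finite graph the rays partition the edges into circuits, which we
call \emph{loops}.

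Give the two mirrors weights $p_1,p_2\ge0$ and the empty vertex weight $p_3\ge0$,
where $p_1+p_2+p_3=1$. For a real \emph{loop weight} $n>0$, the model on the torus
$(\Z/L\Z)^2$ is the probability measure
\[
\mu_L(t)\ \propto\ p_1^{m_1}\,p_2^{m_2}\,p_3^{m_3}\;n^{k(t)},
\]
where $m_i$ is the number of vertices of type $i$ and $k(t)$ is the number of
loops. Rays cross only at empty vertices.

Several classical models are special cases. For $n=1$ this is the Lorentz lattice
gas of Ruijgrok and Cohen~\cite{RC88}. For $p_3=0$ the loops are the interfaces of
the self-dual random-cluster model with $q=n^2$. For $n=2$, orienting the loops
gives the six-vertex model in its disordered phase. General $n$ has been studied
in physics as the basic model of dense loops with
crossings~\cite{MNR98,JRS03,NSSO13}, where the phase with $n<2$ is predicted to be
massless. Ryan~\cite{Rya26} states the threshold as a conjecture: for all mirror
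weights and every Gibbs measure, connection probabilities decay polynomially if
$1\le n\le2$ and exponentially if $n>2$. He suggests that the first alternative
may extend to $0<n<1$.

Lower bounds on the size of loops are known in the following cases.
\begin{itemize}[itemsep=0mm]
\item For $p_3=0$ and $1\le n\le2$, they follow from the continuity of the
random-cluster transition~\cite{DST17,DLM18}. The proofs use the FKG inequality.
\item For $n=1$, Kozma and Sidoravicius~\cite{KS15} showed that a ray reaches
distance $\ell$ with probability at least $1/(2\ell+1)$. The proof uses the
independence of the mirrors.
\item For $n=2$ and $p_3\le\min(p_1,p_2)$, Ryan~\cite{Rya26} excluded exponential
decay, and he obtained polynomial bounds for all pairs of edges when $p_1=p_2$.
The proof uses the delocalization of the six-vertex height function
(see~\cite{GL25}).
\end{itemize}
When $p_3>0$ and $n\notin\{1,2\}$, none of these tools is available. To our
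knowledge exponential decay had not been excluded at any such point. We exclude it
throughout the range $n\le2$.

Let $|x|$ be the maximum norm, and let $0\conn\partial_\ell$ be the event that a
ray through the origin reaches a vertex at distance $\ell$. A loop
\emph{surrounds} a face if it winds around the face an odd number of times.

\begin{thm}\label{main}
Let $0<n\le2$, and let $p_1,p_2,p_3$ be arbitrary.
\begin{enumerate}[(1),itemsep=0mm]
\item There is $c=c(n)>0$ such that $\mu_L(0\conn\partial_\ell)\ge c\,\ell^{-4}$
for all $\ell\ge1$ and $L\ge12\ell$.
\item Let $\mu$ be any subsequential weak limit of $\mu_L$ as $L\to\infty$. Either
an infinite ray exists with positive probability, or $\mu$ is mixing and almost
surely every face is surrounded by infinitely many loops. In both cases
$\sum_{\ell}\mu(0\conn\partial_\ell)=\infty$.
\item Suppose $p_1=p_2>0$. There is $c'=c'(n,p_1)>0$ such that for all $x\ne0$ and
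$L\ge6|x|$, any edge at $0$ and any edge at $x$ lie on the same loop with
$\mu_L$-probability at least $c'|x|^{-20}$.
\end{enumerate}
\end{thm}

The hypothesis $n\le2$ cannot be dropped, because for $n>2$, $p_1=p_2$ and $p_3=0$
the loops have exponential tails~\cite{DGHMT21}. Part~(2) recovers the
Kozma--Sidoravicius exponent in summed form for every $n\le2$. Part~(3) appears to
be new even for $n=1$. Theorem~\ref{main} is the lower-bound half of Ryan's
conjecture, for the torus and its limits. We do not prove the upper bound, and we
do not treat arbitrary Gibbs measures.

Our starting point is an idea of Cai, Liu and Lu~\cite{CLL17}. They write a
six-vertex signature as a nonnegative combination of the three pairings, and they
deduce that its triangle inequalities are inherited by every gadget. Applied to
the gadget obtained by cutting two edges, this \emph{confinement theorem} compares
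partition functions with and without defects. We follow the same plan for real
$n$. Nonnegativity of the pairing weights holds for every $n>0$, so it cannot
detect the threshold, and a stronger invariant is needed. We attach a quadratic
form to a network with two cuts and prove in Section~\ref{sec:confinement} that it
has at most one positive eigenvalue if $n\le2$.

Two inequalities follow, on every 4-regular graph. Connection probabilities are
supermultiplicative up to a factor of $4$ (Theorem~\ref{triangle}). The covariance
of two observables is at most a constant times the expected number of connected
pairs of vertices between their supports (Theorem~\ref{cov}). In
Section~\ref{sec:loops} we show that small loops would force a checkerboard order
that contradicts the covariance bound.

Other ingredients also have precedents. The weight that we give to networks with
defects counts cycle-rooted spanning forests, as in~\cite{For93,Ken11}. The step
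in which quadratic forms with a common derivative are added comes from the theory
of log-concave and Lorentzian polynomials~\cite{ALOV24,BH20}. The recursion in
Lemma~\ref{transport} is modeled on the transport argument in OpenAI's algorithm
for counting common bases of two matroids~\cite{Ope26}; see also Chen and
Liu~\cite{CL26}. That argument is not directly applicable, since a pairing
consists of two links that must be chosen together. The parity obstruction goes
back to Lieb, Schultz and Mattis~\cite{LSM61}, and in loop language to Aizenman
and Nachtergaele~\cite{AN94}. Our proofs do not rely on any of these results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Loop Models as Networks}

Let $G=(V,E)$ be a finite 4-regular multigraph. Each vertex $v$ has a probability
distribution $p_v$ on its three pairings, and zero entries are allowed. The
\emph{loop model} on $G$ is
\[
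\mu(t)=\frac1Z\,n^{k(t)}\prod_{v\in V}p_v(t_v).
\]
For edges $e,e'$, let $\tau(e,e')$ be the probability that they lie on the same
loop. For vertices $r,s$, write $r\conn s$ if some loop visits both.

Call the half-edges of $G$ \emph{ports}, and let $P$ be the set of ports. A
\emph{link} is an unordered pair of ports. The two ports may be equal, in which
case the link is a \emph{self-link}. An edge of $G$ is a link, and a pairing
consists of two links. We consider graphs $H$ with vertex set $P$ whose edges are
links, with repetitions allowed, and we define
\[
\varphi(H)=
\begin{cases}
n^{\#\text{components of }H}&\text{if every component has as many links as ports,}\\
0&\text{otherwise.}
\end{cases}
\]
If $H$ consists of $E$ and the pairings of a configuration $t$, then
$\varphi(H)=n^{k(t)}$. For a real linear combination $u=\sum_au_aa$ of links, put
$\varphi(H+u)=\sum_au_a\varphi(H+a)$. Define $\varphi(H+u+u')$ bilinearly in the
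same way. We use the following property repeatedly.
\begin{itemize}
\item[$(*)$] Replacing a tree in $H$ by another tree on the same set of ports does
not change $\varphi(H)$.
\end{itemize}
Indeed, each component keeps its ports and its number of links. For each pairing
$\sigma$ at a vertex, fix a link $b_\sigma$ that joins its two pairs. Then
$\sigma+b_\sigma$ is a tree on the four ports of that vertex.

A \emph{network} $\N=(F,U)$ consists of a graph $F$ on $P$ and a set $U\subseteq V$
of \emph{free} vertices. For a choice $t$ of pairings on $U$, let $H_t$ be $F$
together with these pairings. We require $H_t$ to have maximum degree at most two.
Its components are then cycles and paths, where an isolated port counts as a path.
The number of paths equals the number of ports minus the number of links. It does
not depend on $t$, and we call it the \emph{deficiency} of $\N$.

The symbol $\E$ always denotes expectation over \emph{independent} pairings
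$t_v\sim p_v$, $v\in U$. The \emph{signature} of a network is
\[
m_\N(u)=\E\,\varphi(H_t+u)\quad\text{for deficiency one},\qquad
Q_\N(u,u')=\E\,\varphi(H_t+u+u')\quad\text{for deficiency two}.
\]
Its values on links are nonnegative. Once a free vertex $v$ has been specified,
$\N_\sigma$ denotes the network in which $v$ is no longer free and its pairing
$\sigma$ is added to $F$.

A free vertex is \emph{exposed} if one of its ports is connected in $F$ to a port
of degree less than two in $H_t$. Degrees do not depend on $t$, so neither does
this notion. An exposed vertex has a pair on a path of $H_t$ for every $t$. If no
vertex is exposed, then the paths of $H_t$ are components of $F$. They are then
the same for all $t$, and they avoid the free vertices.

\subsection{Quadratic Forms}

A real symmetric bilinear form is \emph{confined} if it has at most one positive
eigenvalue. Equivalently, it is negative semidefinite on a subspace of codimension
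at most one. The following standard facts are proved in the Appendix.

\begin{lem}\label{forms}
Let $Q$ be confined.
\begin{enumerate}[(a),itemsep=0mm]
\item If $Q(b,b)\ge0$ and $Q(b,\cdot)\ne0$, then $Q(u,u)\le0$ whenever $Q(b,u)=0$.
\item If $a_1,\dots,a_4$ satisfy $Q_{ij}:=Q(a_i,a_j)\ge0$ for all $i,j$, then
\[
\sqrt{Q_{14}Q_{23}}\le\sqrt{Q_{12}Q_{34}}+\sqrt{Q_{13}Q_{24}}.
\]
\item Suppose $a_1,a_2,a_3$ satisfy $Q(a_i,a_i)\ge0$, and $Q(a_i,a_j)=J>0$ for
$i\ne j$. For any $u$, with $z_i=Q(u,a_i)$,
\[
J\,Q(u,u)\le z_1(z_2+z_3)-\tfrac12z_1^2.
\]
\end{enumerate}
\end{lem}

\section{Confinement Theorems}\label{sec:confinement}

From now on $0<n\le2$.

\begin{thm}\label{conf}
The signature of every network of deficiency two is confined.
\end{thm}

\begin{thm}\label{triangle}
In every loop model, $\tau(e,e'')\ge\frac14\,\tau(e,e')\,\tau(e',e'')$ for all
edges $e,e',e''$.
\end{thm}

We first compute the signature of a single configuration. Let $H$ consist of two
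paths $A,B$ and $k$ cycles. Define three linear functionals by their values on a
link $a$:
\begin{itemize}[itemsep=0mm]
\item $\alpha(a)=n$ if both ends of $a$ are in $A$, $\alpha(a)=1$ if $a$ joins $A$
to a cycle, and $\alpha(a)=0$ otherwise;
\item $\beta(a)$ is defined in the same way with $B$ in place of $A$;
\item $\gamma(a)=1$ if $a$ joins $A$ to $B$, and $\gamma(a)=0$ otherwise.
\end{itemize}
Two added links give a nonzero weight in three situations. They may repair $A$ and
$B$ separately. One may join $A$ to $B$ while the other repairs the resulting
tree. Or both may join $A$ to $B$, which creates one new cycle. Hence
\begin{equation}\label{eq:base}
\begin{aligned}
n^{-k}\varphi(H+u+u)&=2\alpha\beta+2\gamma(\alpha+\beta)+n\gamma^2\\
&=2(\alpha+\gamma)(\beta+\gamma)-(2-n)\gamma^2,
\end{aligned}
\end{equation}
where the functionals are evaluated at $u$. Since $n\le2$, this is nonpositive
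whenever $(\alpha+\gamma)(u)=0$.

\begin{proof}[Proof of Theorem~\ref{conf}]
We use induction on the number of free vertices. If no vertex is exposed, then
$A$ and $B$ do not depend on $t$, and neither do $\alpha,\beta,\gamma$. So $Q_\N$
is a positive multiple of the right side of~\eqref{eq:base}, and it is confined.

Otherwise let $v$ be exposed, and put $Q_\sigma=Q_{\N_\sigma}$. Then
$Q_\N=\sum_\sigma p_v(\sigma)Q_\sigma$, and each $Q_\sigma$ is confined by
induction. By $(*)$, the functional
\[
\rho=Q_\sigma(b_\sigma,\cdot)
\]
is the same for all three pairings $\sigma$.

We claim that $\rho\ne0$. Take any configuration of $\N_\sigma$ that has positive
probability. One end of $b_\sigma$ lies on a path, because $v$ is exposed. Adding
$b_\sigma$ therefore joins this path to the other path, joins it to a cycle, or
closes a cycle within it. In each case exactly one component is a tree, and every
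other component has as many links as ports. A self-link $a$ on that tree gives a
positive weight. All other contributions to $\rho(a)$ are nonnegative, so
$\rho(a)>0$.

Since $Q_\sigma(b_\sigma,b_\sigma)\ge0$, Lemma~\ref{forms}(a) shows that each
$Q_\sigma$ is negative semidefinite on the hyperplane $\ker\rho$. The same is then
true of their nonnegative combination $Q_\N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{triangle}]
The inequality is trivial if two of the edges coincide, so assume that they are
distinct. Let $Q$ be the signature of the network $(E\setminus\{e,e'\},V)$. Put
$a_1=e$ and $a_2=e'$. Let $a_3$ be the average of the self-links at the two ports
of $e'$, and let $a_4$ be the self-link at one port of $e''$.

Cutting a loop once and adding a self-link preserves the weight if the self-link
is on that loop, and gives weight zero otherwise. In the notation of
Lemma~\ref{forms}(b), this gives
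\[
Q_{12}=Q_{13}=Z,\qquad Q_{14}=Z\tau(e',e''),\qquad
Q_{23}=Z\tau(e,e'),\qquad Q_{24}=Z\tau(e,e'').
\]

For $Q_{34}$, fix a configuration $t$. Each of the two paths must receive one
self-link. If $e$ and $e'$ lie on different loops, the contribution is $n^{k(t)}$
when $e''$ lies on the loop of $e$, and zero otherwise. If they lie on the same
loop, the two paths are arcs of this loop, and each arc contains one port of $e'$.
Again $e''$ must lie on the loop of $e$. In that case exactly one of the two
self-links in $a_3$ is on the arc that avoids $e''$, so the contribution is
$\frac12n^{k(t)+1}\le n^{k(t)}$. Thus $Q_{34}\le Z\tau(e,e'')$.

Theorem~\ref{conf} and Lemma~\ref{forms}(b) now give
$\sqrt{\tau(e,e')\tau(e',e'')}\le2\sqrt{\tau(e,e'')}$.
\end{proof}

\begin{rem}
When $Q_{12}=Q_{34}$, $Q_{13}=Q_{24}$ and $Q_{14}=Q_{23}$, Lemma~\ref{forms}(b) has
the form of the triangle inequality in~\cite{CLL17}. For $n>2$, the
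form~\eqref{eq:base} has two positive eigenvalues as soon as $H$ is such that
$\alpha,\beta,\gamma$ are independent.
\end{rem}

\section{Decorrelation}\label{sec:cov}

This section shows that observables can be correlated only to the extent that
loops connect them.

\begin{thm}\label{cov}
There is a constant $C=C(n)$ with the following property. In every loop model, if
$f$ and $g$ depend only on the pairings in disjoint sets $R$ and $S$ of vertices,
respectively, then
\[
|\Cov_\mu(f,g)|\le C\,\|f\|_\infty\|g\|_\infty\sum_{r\in R}\sum_{s\in S}\mu(r\conn s).
\]
\end{thm}

The main step is to split a signed weight of total mass zero into terms, one for
each vertex, that average to zero at that vertex. Let $\N$ be a network of
deficiency one and let $s$ be a free vertex. Put
\[
\varphi_s(t)=\varphi(H_t+b_{t_s}).
\]
By $(*)$, this does not depend on $t_s$. For a pair $\pi$ of ports of $s$, let
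$\N^\pi$ be the network in which $s$ is no longer free and only the link $\pi$ is
added to $F$. It has deficiency two. Define
\[
Q^s=\sum_\sigma p_s(\sigma)\sum_{\pi\in\sigma}Q_{\N^\pi}.
\]

\begin{lem}\label{transport}
Let $\N=(F,U)$ have deficiency one, and suppose that $m_\N(u)=0$. Then there are
functions $\theta_s(t)$, $s\in U$, such that
\begin{enumerate}[(i),itemsep=0mm]
\item $\varphi(H_t+u)=\sum_{s\in U}\theta_s(t)\varphi_s(t)$ for every $t$;
\item $\theta_s$ averages to zero over $t_s\sim p_s$ when the other pairings are
fixed;
\item $\E[\theta_s^2\varphi_s]\le-Q^s(u,u)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $|U|$.

Suppose first that no vertex is exposed, and let $A$ be the path. Let $\lambda$ be
the functional with value $n$ on links inside $A$, value $1$ on links with exactly
one end in $A$, and value $0$ on other links. Then $\varphi(H_t+u)$ is a positive
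multiple of $\lambda(u)$ for every $t$, so $m_\N(u)=0$ forces $\lambda(u)=0$. Take
$\theta_s=0$ for all $s$. Properties (i) and (ii) hold. In every configuration of
$\N^\pi$ one of the two paths is $A$, and $\alpha+\gamma=\lambda$. So
\eqref{eq:base} gives $Q^s(u,u)\le0$, which is (iii).

Now let $v$ be exposed. Then $\varphi_v(t)>0$ for every $t$. Put
\[
J=\E\,\varphi_v>0,\qquad d_\sigma=m_{\N_\sigma}(u),\qquad
u^\sigma=u-\frac{d_\sigma}{J}\,b_\sigma,
\]
where $\sigma$ ranges over the pairings at $v$. The hypothesis on $u$ says that
\begin{equation}\label{eq:balance}
\sum_\sigma p_v(\sigma)\,d_\sigma=0.
\end{equation}
Since $m_{\N_\sigma}(b_\sigma)=J$, we have $m_{\N_\sigma}(u^\sigma)=0$. On
configurations with $t_v=\sigma$, set $\theta_v=d_\sigma/J$. For $s\ne v$, let
$\theta_s$ on these configurations be the function that the induction hypothesis
provides for $\N_\sigma$ and $u^\sigma$. Property (i) follows from
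\[
\varphi(H_t+u)=\varphi(H_t+u^\sigma)+\theta_v\varphi_v.
\]
Property (ii) follows from \eqref{eq:balance} for $v$, and from the induction
hypothesis for $s\ne v$.

We check (iii) for $s\ne v$. Let $Q^s_\sigma$ be the form $Q^s$ of the network
$\N_\sigma$, so that $Q^s=\sum_\sigma p_v(\sigma)Q^s_\sigma$. By induction,
\begin{align*}
\E[\theta_s^2\varphi_s]
&\le-\sum_\sigma p_v(\sigma)\,Q^s_\sigma(u^\sigma,u^\sigma)\\
&=-Q^s(u,u)+\frac2J\sum_\sigma p_v(\sigma)\,d_\sigma\,Q^s_\sigma(u,b_\sigma)
-\frac1{J^2}\sum_\sigma p_v(\sigma)\,d_\sigma^2\,Q^s_\sigma(b_\sigma,b_\sigma).
\end{align*}
By $(*)$, the value $Q^s_\sigma(u,b_\sigma)$ does not depend on $\sigma$. The
middle term therefore vanishes by \eqref{eq:balance}. The last sum is nonnegative,
so (iii) holds for $s$.

It remains to check (iii) for $v$. Number its ports $1,2,3,4$. For each port $i$,
replace the pairing at $v$ by a tree on the other three ports, and let $y_i$ be
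the resulting value of $\E\,\varphi(H+u)$. By $(*)$, the choice of tree is
irrelevant.

Consider $\sigma=\{12,34\}$ and $\pi=12$, and take the three links $a_1=34$,
$a_2=14$, $a_3=13$. Any two of them form, together with $\pi$, a tree on all four
ports. Hence $Q_{\N^\pi}(a_i,a_j)=J$ for $i\ne j$. Moreover
\[
Q_{\N^\pi}(u,a_1)=d_\sigma,\qquad Q_{\N^\pi}(u,a_2)=y_3,\qquad
Q_{\N^\pi}(u,a_3)=y_4.
\]
Theorem~\ref{conf} and Lemma~\ref{forms}(c) give
\[
J\,Q_{\N^\pi}(u,u)\le d_\sigma(y_3+y_4)-\tfrac12d_\sigma^2.
\]
For $\pi=34$ the same bound holds with $y_1+y_2$ in place of $y_3+y_4$. The other
two pairings are symmetric, so for every $\sigma$,
\[
J\sum_{\pi\in\sigma}Q_{\N^\pi}(u,u)\le d_\sigma(y_1+y_2+y_3+y_4)-d_\sigma^2.
\]
Average over $\sigma\sim p_v$. The term linear in $d_\sigma$ vanishes by
\eqref{eq:balance}, and we obtain
\[
-Q^v(u,u)\ge\frac1J\sum_\sigma p_v(\sigma)\,d_\sigma^2=\E[\theta_v^2\varphi_v].
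\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cov}]
Below, $C$ denotes constants that depend only on $n$. We first prove that for a
vertex $r\notin S$ and a pairing $\sigma$ with $p_r(\sigma)>0$,
\begin{equation}\label{eq:single}
|\mu(g\mid t_r=\sigma)-\mu(g)|\le C\|g\|_\infty\sum_{s\in S}\mu(r\conn s).
\end{equation}

Number the ports of $r$ so that $\sigma=\{12,34\}$. Let $\N$ be the network with
$F=E+12$ and $U=V\setminus\{r\}$. It has deficiency one. Consider the links $a=34$
and $b=13$. Then $\varphi(H_t+a)$ is the loop-weight factor of the configuration
with $t_r=\sigma$. Also $\varphi(H_t+b)=n^{k_0(t)+1}$, where $k_0(t)$ is the
number of loops that avoid $r$.

Let $\nu$ be the probability measure on pairings on $U$ with weights proportional
to $n^{k_0(t)}\prod_{v\in U}p_v(t_v)$. It does not depend on $\sigma$. Put
\[
u=\frac{a}{m_\N(a)}-\frac{b}{m_\N(b)}.
\]
Then $m_\N(u)=0$, and Lemma~\ref{transport}(i) gives
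\[
\mu(g\mid t_r=\sigma)-\nu(g)=\E[g\,\varphi(H_t+u)]=\sum_{s\in U}\E[g\,\theta_s\varphi_s].
\]
For $s\notin S$, neither $g$ nor $\varphi_s$ depends on $t_s$, so the term
vanishes by (ii). For $s\in S$ we use Cauchy--Schwarz, (iii), and the fact that
$Q^s(a,a)$ and $Q^s(b,b)$ are nonnegative:
\begin{equation}\label{eq:cs}
|\E[g\,\theta_s\varphi_s]|\le\|g\|_\infty
\left(\frac{2\,Q^s(a,b)\;\E\,\varphi_s}{m_\N(a)\,m_\N(b)}\right)^{1/2}.
\end{equation}

Every graph that occurs on the right side of \eqref{eq:cs} differs from a loop
configuration only in the links at $r$ and at $s$. At most eight components meet
these two vertices. So whenever the weight $\varphi$ of such a graph is nonzero,
it is within a factor $\max(n,1/n)^8$ of the weight of the loop configuration. In
particular $m_\N(a)\ge Z/C$ and $m_\N(b)\ge Z/C$.

Next, delete the pairings at $r$ and $s$ from a loop configuration. The event
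$r\conn s$ occurs exactly when one of the resulting paths joins a port of $r$ to a
port of $s$. Thus it does not depend on $t_r$ or $t_s$. If it does not occur, the
ports of $r$ are joined to each other by two paths, and $\varphi$ vanishes unless
there are exactly two links at $r$. The graphs counted by $\varphi_s$ have one
link at $r$, and those counted by $Q^s(a,b)$ have three. Therefore
\[
\E\,\varphi_s\le CZ\,\mu(r\conn s),\qquad Q^s(a,b)\le CZ\,\mu(r\conn s).
\]
Substituting into \eqref{eq:cs} yields
\[
|\mu(g\mid t_r=\sigma)-\nu(g)|\le C\|g\|_\infty\sum_{s\in S}\mu(r\conn s).
\]
Since $\mu(g)$ is an average of the values $\mu(g\mid t_r=\sigma)$, this proves
\eqref{eq:single}.

Finally, write $R=\{r_1,\dots,r_m\}$, and let
$M_j=\mu(g\mid t_{r_1},\dots,t_{r_j})$. Conditioning on some pairings gives
another loop model, in which the corresponding distributions $p_v$ are point
masses. Applying \eqref{eq:single} to this model gives
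\[
|M_j-M_{j-1}|\le C\|g\|_\infty\sum_{s\in S}
\mu(r_j\conn s\mid t_{r_1},\dots,t_{r_{j-1}}).
\]
Now $\Cov_\mu(f,g)=\mu\big(f\cdot(M_m-M_0)\big)$. Taking expectations in the last
display and summing over $j$ completes the proof.
\end{proof}

\section{Large Loops}\label{sec:loops}

We return to the square lattice. Crossing an edge changes the number of
surrounding loops by exactly one. If all loops were small, the parity of this
number would be a local observable that forms a checkerboard pattern over long
distances. Theorem~\ref{cov} forbids this.

\begin{proof}[Proof of Theorem~\ref{main}]
(1) Write $\varepsilon=\mu_L(0\conn\partial_\ell)$. Call a loop \emph{small} if it
is contained in a translate of $[0,2\ell]^2$. The edges of a small loop form the
boundary of a unique set of faces in that box, namely the faces that it surrounds.
For a face $X$, let
\[
O_X=(-1)^{\#\{\text{small loops surrounding }X\}}.
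\]
This depends only on the pairings in the $4\ell\times4\ell$ block $R_X$ of
vertices centered at $X$.

Let $X$ and $X'$ be faces that share an edge $e$. The only small loop that can
surround exactly one of them is the loop through $e$. Hence $O_{X'}=-O_X$ whenever
that loop is small. A loop that is not small reaches distance $\ell$ from each of
its vertices, so by translation invariance
\[
\mu_L(O_{X'}\ne-O_X)\le\varepsilon.
\]
The mean $\mu_L(O_X)$ is the same for all faces. Since
$|\mu_L(O_X+O_{X'})|\le2\varepsilon$, it has absolute value at most $\varepsilon$.

Let $Y=X+(6\ell,0)$. We pass from $X$ to $Y$ by crossing $6\ell$ edges, an even
number. So $O_Y=O_X$ except with probability at most $6\ell\varepsilon$, and
\[
\Cov(O_X,O_Y)\ge1-12\ell\varepsilon-\varepsilon^2.
\]
As $L\ge12\ell$, the blocks $R_X$ and $R_Y$ are at distance more than $\ell$ on
the torus. Thus $\mu_L(r\conn s)\le\varepsilon$ for $r\in R_X$ and $s\in R_Y$, and
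Theorem~\ref{cov} gives
\[
\Cov(O_X,O_Y)\le C(4\ell)^4\varepsilon.
\]
Together the two bounds give $1\le(13+256C)\,\ell^4\varepsilon$.

\medskip
(2) The measure $\mu$ is translation invariant. The event $0\conn\partial_\ell$ is
local, so $\varepsilon_\ell:=\mu(0\conn\partial_\ell)$ is the limit of its
probabilities on the tori. If an infinite ray exists with positive probability,
then $\varepsilon_\ell$ does not tend to zero, and its sum diverges.

Suppose instead that almost surely all rays are closed, so that
$\varepsilon_\ell\to0$. Let $f$ and $g$ be local functions whose supports $R$ and
$S$ are at distance $d\ge1$. Apply Theorem~\ref{cov} on the tori and pass to the
limit:
\[
|\Cov_\mu(f,g)|\le C\|f\|_\infty\|g\|_\infty|R||S|\,\varepsilon_d.
\]
Hence $\mu$ is mixing.

The numbers of loops surrounding two adjacent faces differ by one. So the event
that these numbers are finite is translation invariant, and it has probability $0$
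or $1$. Suppose that it has probability $1$. Then
$O=(-1)^{\#\{\text{loops surrounding }X\}}$ is well defined, and it changes sign
under translation by $(1,0)$. It therefore has mean zero and variance one, and it
is invariant under translation by $(2,0)$. This contradicts mixing. Thus every
face is almost surely surrounded by infinitely many loops.

A loop that surrounds the face $[-1,0]\times[0,1]$ contains an edge
$\{(j,0),(j,1)\}$ with $j\ge0$, and it also contains a vertex with negative first
coordinate. So it reaches distance $j+1$ from $(j,0)$. Distinct loops use distinct
edges, so almost surely this happens for infinitely many $j$. The Borel--Cantelli
lemma gives $\sum_j\varepsilon_{j+1}=\infty$.

\medskip
(3) In this part constants may depend on $n$ and $p_1$. Two perpendicular edges at
a vertex are paired by one of the mirrors. Changing one pairing changes $k(t)$ by
at most one, so that mirror has probability at least $p_1\min(n,1/n)$. By
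Theorem~\ref{triangle}, it follows that $\tau(e,e')\ge c$ for any two edges with a
common vertex.

Let $h(x,y)=\mu_L(x\conn y)$. It is at most the sum of $\tau$ over the sixteen
pairs consisting of an edge at $x$ and an edge at $y$. Two more applications of
Theorem~\ref{triangle} show that
\[
c\,h(x,y)\le\tau(e,e')\le h(x,y)
\qquad\text{for all edges }e\ni x,\ e'\ni y.
\]
Consequently
\begin{equation}\label{eq:super}
h(x,z)\ge c\,h(x,y)\,h(y,z)\qquad\text{for all vertices }x,y,z.
\end{equation}

Let $1\le\ell\le L/12$. There are $8\ell$ vertices at distance $\ell$ from the
origin, so by part (1) one of them, $y$, has $h(0,y)\ge c\ell^{-5}$. Since
$p_1=p_2$, the measure is invariant under all symmetries of the square, and we may
take $y=(\ell,j)$. Reflection in the vertical line through $y$ gives
$h(y,(2\ell,0))=h(0,y)$. By \eqref{eq:super},
\[
h(0,(2\ell,0))\ge c\,\ell^{-10}.
\]
The same bound holds in the other three axis directions, and $h=1$ for adjacent
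vertices. Any $x$ with $6|x|\le L$ is reached from $0$ by at most one even
horizontal step, one even vertical step, and two unit steps. Applying
\eqref{eq:super} along these steps gives $h(0,x)\ge c|x|^{-20}$, and the bound for
edges follows.
\end{proof}

\begin{rem}
If $\mu$ has no infinite ray, the connection probabilities on the tori converge
along the subsequence to those of $\mu$. Part~(3) then holds for $\mu$ as well.
\end{rem}

\section{Open problems}

The main remaining question is the upper bound. For $n<2$ and $p_3>0$ it is not
known whether connection probabilities tend to zero, even when $n=1$. The
heuristics of~\cite{JRS03,NSSO13} predict logarithmic decay there, so the
exponents in Theorem~\ref{main} should be far from optimal. It would also be
interesting to extend Theorem~\ref{main} to all Gibbs measures, and to remove the
assumption $p_1=p_2$ from part~(3).

\appendix
\section*{Appendix}

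\begin{proof}[Proof of Lemma~\ref{forms}]
(a) Suppose that $Q(u,u)>0$ and $Q(b,u)=0$. The space is the direct sum of $\R u$
and $W=\{w:Q(u,w)=0\}$. Since $Q$ is confined, it is negative semidefinite on $W$.
As $b\in W$ and $Q(b,b)\ge0$, we get $Q(b,b)=0$. Cauchy--Schwarz for $-Q$ on $W$
then gives $Q(b,w)=0$ for all $w\in W$. Hence $Q(b,\cdot)=0$, a contradiction.

\medskip
For the other two parts, note that a form stays confined when it is composed with
a linear map, and when a positive semidefinite form is subtracted from it. So the
Gram matrix of any list of vectors is confined, and it stays confined when
nonnegative diagonal entries are replaced by zero.

\medskip
(b) Let $M$ be the matrix $(Q_{ij})$ with its diagonal replaced by zero. It is
confined and has trace zero. Either it is singular, or it has one positive and
three negative eigenvalues. In both cases $\det M\le0$. With
$x=\sqrt{Q_{14}Q_{23}}$, $y=\sqrt{Q_{12}Q_{34}}$ and $z=\sqrt{Q_{13}Q_{24}}$,
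\[
\det M=(x+y+z)(x-y-z)(x-y+z)(x+y-z).
\]
If $x>y+z$, then all four factors are positive, a contradiction.

\medskip
(c) Take the Gram matrix of $u,a_1,a_2,a_3$ and replace its last three diagonal
entries by zero. Its lower block is $M=J(\mathbf1\mathbf1^{\mathsf T}-I)$. This
block has a positive eigenvalue, and its inverse is
$J^{-1}(\frac12\mathbf1\mathbf1^{\mathsf T}-I)$. The whole matrix is confined, so
the Schur complement $Q(u,u)-z^{\mathsf T}M^{-1}z$ is nonpositive. Therefore
\[
J\,Q(u,u)\le\tfrac12(z_1+z_2+z_3)^2-z_1^2-z_2^2-z_3^2
=z_1(z_2+z_3)-\tfrac12z_1^2-\tfrac12(z_2-z_3)^2.\qedhere
\]
\end{proof}

\end{document}
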